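\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A}
\newcommand{\TT}{\mathbf T}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\YY}{\mathcal Y}
\newcommand{\CC}{\mathcal C}
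\newcommand{\UU}{\mathcal U}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\e}{\mathbf e}
\newcommand{\ov}{\overline}
\newcommand{\til}{\widetilde}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ps}{\mathrm{ps}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\title{Ordinary automorphy lifting with arbitrary residual image}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $F$ be a CM or totally real field and $p$ an odd prime with $\zeta_p\notin F$. We prove an automorphy lifting theorem for regular ordinary $n$-dimensional $p$-adic representations of $G_F$, with no self-duality and no hypothesis on the residual image. As a consequence, for $p>n$, every regular ordinary representation which is unramified almost everywhere and irreducible on all open subgroups is potentially automorphic.
\end{abstract}

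\maketitle
\tableofcontents

\section{Introduction}

Our starting point is the ordinary automorphy lifting theorem for $\GL_n$ over CM fields \cite[Theorem~6.1.2]{ACC} and its refinement by Miagkov and Thorne \cite{MT}, who weakened the condition on the residual image from `enormous' to `adequate'. Here we remove the conditions on the residual image altogether. The residual representation may be reducible, or even trivial. We use instead a condition in characteristic $0$.

\begin{defn}
A continuous representation $\rho:G_F\to\GL_n(\ov\Q_p)$ is \textbf{rich} if
\begin{enumerate}
\item its restriction to every open subgroup is irreducible, and
\item the Zariski closure $H\subset\PGL_n$ of its projective image has a number of components prime to $p$.
\end{enumerate}
\end{defn}

If $\rho$ has distinct Hodge--Tate weights and $p>n$, then (2) follows from (1). Indeed, by Sen's theorem a maximal torus of $H$ has $n$ distinct weight lines. By (1) it is its own centralizer in $H$, so $\pi_0(H)$ is a subquotient of $S_n$.

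We prove the following results.

\begin{thm}\label{thm:lift}
Let $F$ be an imaginary CM or totally real field, let $n\ge2$, and let $p$ be an odd prime with $\zeta_p\notin F$. Let $\rho:G_F\to\GL_n(\ov\Q_p)$ be continuous, and assume:
\begin{enumerate}
\item $\rho$ is ramified at only finitely many places.
\item $\rho$ is ordinary of some weight $\lambda\in(\Z^n_+)^{\Hom(F,\ov\Q_p)}$. That is, for $v\mid p$, the restriction $\rho|_{G_{F_v}}$ is conjugate to an upper triangular representation whose diagonal characters satisfy
\[\psi_{v,i}(\Art_{F_v}u)=\prod_{\tau:F_v\to\ov\Q_p}\tau(u)^{-(\lambda_{\tau,n+1-i}+i-1)}\]
for $u$ in an open subgroup of $\OO_{F_v}^\times$.
\item $\rho$ is rich.
\item There are an isomorphism $\iota:\ov\Q_p\to\mathbf C$ and an $\iota$-ordinary regular algebraic cuspidal representation $\pi$ of $\GL_n(\A_F)$ such that $r_\iota(\pi)$ is rich and $\ov{r_\iota(\pi)}\cong\ov\rho$.
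\end{enumerate}
Then $\rho\cong r_\iota(\Pi)$ for an $\iota$-ordinary cuspidal representation $\Pi$ of $\GL_n(\A_F)$ of weight $\iota\lambda$.
\end{thm}

\begin{thm}\label{thm:pot}
Let $F,n,p$ be as above, and let $\rho$ satisfy (1)--(3). Then $\rho|_{G_{F'}}$ is automorphic for some finite CM extension $F'/F$. In particular, almost all Frobenius elements have algebraic eigenvalues under $\rho$. If $F$ is imaginary, then $\lambda_{\tau,i}+\lambda_{\tau c,n+1-i}$ is independent of $\tau$ and $i$, and the partial $L$-function of $\iota\rho$ continues meromorphically to $\mathbf C$.
\end{thm}

\begin{cor}\label{cor:SW}
Let $F$ be totally real, let $p$ be odd, and let $\rho$ satisfy (1)--(3). Suppose that every complex conjugation has trace $0$ or $\pm1$. Suppose that $\ov\rho$ is a sum of characters whose ratios are each totally even or totally odd (the parity condition on the ratios is empty for $F=\Q$). Then $\rho$ is automorphic over $F$.
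\end{cor}

The ordinary lifting theorems of \cite{ACC} and \cite{MT} ask that $\ov\rho$ be absolutely irreducible and decomposed generic, with enormous or adequate image, that it be scalar on some element outside $G_{F(\zeta_p)}$, and that $p>n$. Qian's potential automorphy theorem \cite[Theorem~1.4]{Qian} has the residual hypotheses of \cite{ACC}. Theorem~\ref{thm:pot} makes no reference to $\ov\rho$, and proves the potential form of the Fontaine--Mazur--Langlands conjecture for rich ordinary representations. Earlier lifting theorems for reducible $\ov\rho$ concern $\GL_2$ over totally real fields \cite{SW,Pan,DT}, or conjugate self-dual representations with a Steinberg place \cite{Tho15,ANT}. Corollary~\ref{cor:SW} is an analogue of the theorems of Skinner--Wiles and Dotto--Thorne in every dimension, without self-duality. We do not treat $p=2$, fields containing $\zeta_p$, non-ordinary representations, or induced representations. Some representations of the last two kinds are covered by \cite{MT}.

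The argument runs as follows. Put $x=\rho$ and $y=r_\iota(\pi)$. After a solvable base change we find Taylor--Wiles places and representations $x_t,y_t$ of a patched Galois group over $\OO[[t]]$. They specialize to $x,y$ at $t=0$, are constant at the bad places, and have the same \emph{irreducible} reduction $z$ over $k((t))$. This uses Shafarevich's theorem on embedding problems and Newton's method. We then carry automorphy from $y$ to $z$, apply Taylor's Ihara avoidance argument \cite{Tay,ACC} at $z$, and go on to $x$.

There are two difficulties on the automorphic side. First, the residual Frobenius elements at our Taylor--Wiles places may be scalar, so we have no bound for the ranks of the complexes to be patched. We patch them over a noncommutative ring and attach a $p$-adic multiplicity to each component of the support. Second, we need local-global compatibility near $z$, at a maximal ideal which may be Eisenstein. We deduce it from the quantitative vanishing theorem of A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW}, by a variant of the degree shifting in \cite{ACC,AHTW}.

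Several other ideas are borrowed. Patching at one-dimensional primes comes from \cite{SW,Tho15,Pan}, and patched Galois groups appear in \cite{DT}. Lifting with a dual Selmer group of bounded exponent is in the spirit of \cite{FKP}, and Taylor--Wiles places adapted to a $p$-adic representation are used in \cite{NT23}.

\subsection{Notation}
Our normalizations of $\Art$, of the geometric Frobenius $\Frob$, of $r_\iota(\pi)$ and of Hecke operators are those of \cite{ACC}. We write $\epsilon$ for the cyclotomic character, $\ov\rho$ for the semisimplified reduction, $c$ for complex conjugation, $\rho^\perp=\rho^{c,\vee}\epsilon^{1-2n}$, and $G_v=G_{F_v}$. A matrix attached to $\Frob_w$ is \emph{generic} if its eigenvalues satisfy $\alpha_i\neq q_w\alpha_j$ for $i\ne j$.

The field $E/\Q_p$ is finite, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $k$. A \emph{coefficient ring} is a complete Noetherian local $\OO$-algebra with finite residue field. We write $\kappa(\p)$ for the residue field of a prime. We fix a non-principal ultrafilter on the set of integers $N\ge1$. Limits in $N$, and the words `almost all $N$', refer to it.

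\section{Complexes of unbounded rank}\label{sec:rank}

Fix integers $r_N\geq1$. For a coefficient ring $A$, let $\RR_A$ be the quotient of $\prod_NM_{r_N}(A)$ by the \emph{null} sequences: those which, for each $j$, vanish modulo $\m_A^j$ for almost all $N$. Then $\RR_A/\m_A^j$ is an ultraproduct of free $A/\m_A^j$-modules, and a diagonal argument shows that $\RR_A$ is $\m_A$-adically complete. Hence $\RR_A$ is flat over $A$, and $\RR_A\otimes_AA'=\RR_{A'}$ for finite local $A$-algebras $A'$. The matrix units $e_{11}$ define an idempotent $\e$ with $\e\RR_A\e=A$.

Let $I_N\subset A$ be ideals tending to $0$. Let $C_N$ be complexes of free $A/I_N$-modules of rank at most $r_N$, lying in a range of degrees independent of $N$. Their \emph{patched complex} $C$ is $\prod_N\Hom_A(A^{r_N},C_N)$ modulo null sequences. It is a bounded complex of finitely generated projective right $\RR_A$-modules. Its formation respects homotopies and passage to quotients of $A$. Let $X(C)\subset\Spec A$ be the zero locus of the ideal of elements which act null-homotopically on $C$.

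\begin{lem}\label{lem:rank}
Let $\Lambda$ be a coefficient ring. For every $\Lambda$-algebra $\Lambda'$ which is a domain, there is a homomorphism $\rk:K_0(\RR_\Lambda\otimes_\Lambda\Lambda')\to\Z_p$ taking the value $1$ on $\e$. It is compatible with all homomorphisms of such algebras.
\end{lem}
\begin{proof}
A square matrix $\alpha$ over $\RR_\Lambda\otimes\Lambda'$ is represented by matrices $\alpha_N$ with entries in one finitely generated $\Lambda$-submodule of $\Lambda'$. Two representatives differ by a sequence which is null in a larger such submodule. These submodules are compact, so
\[\det(1+T\alpha):=\sum_jT^j\lim_N\tr(\wedge^j\alpha_N)\in\Lambda'[[T]]\]
is well defined. It is multiplicative in direct sums and takes the same value on $\alpha\beta$ and $\beta\alpha$. It therefore defines a homomorphism on $K_0$, compatible with base change. It remains to show that for idempotent $\alpha$ it equals $(1+T)^r$ for some $r\in\Z_p$; such an $r$ is unique in any characteristic.

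Choose a non-archimedean absolute value on an algebraic closure of $\Frac\Lambda'$ with $|\Lambda|\le1$ and $|\m_\Lambda|<1$. The entries of $\alpha_N^2-\alpha_N$ have size at most $\varepsilon_N$, where $\varepsilon_N\to0$. So for almost all $N$ each eigenvalue of $\alpha_N$ is within $\varepsilon_N$ of $0$ or $1$. If $s_N$ of them are near $1$, then $|\tr\wedge^j\alpha_N-\binom{s_N}j|\le\varepsilon_N$. Take $r=\lim s_N$.
\end{proof}

Now let $\Lambda=\OO[[t_1,\dots,t_{D-1}]]$ and $A=\Lambda[[w_1,\dots,w_s]]$, and let $C$ be a patched complex over $\RR_A$. Call $\p\in\Spec A$ \emph{finite} if every irreducible component of $X(C)$ through $\p$ is finite over $\Lambda$. Call a component \emph{main} if it is finite and surjective over $\Spec\Lambda$.

\begin{prop}\label{prop:index}
One can attach numbers $\nu_C(\p)\in\Z_p$ to the finite primes and $m_C(Z)\in\Q_p$ to the main components so that the following hold.
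\begin{enumerate}
\item $\nu_C(\p)=\sum_{Z\ni\p}d(\p,Z)m_C(Z)$, where $Z$ runs over main components and the $d(\p,Z)$ are positive integers.
\item If $\varpi\in\p$, then $\nu_C(\p)$ depends only on $C/\varpi$.
\item If $m_C(Z)\ne0$, then $C\otimes_A\kappa(x)\not\simeq0$ for every closed point $x$ of $Z[1/p]$.
\item Let $y$ be a finite prime with $A/y=\OO$. Suppose that
\[C\otimes_A\kappa(y)\simeq\bigoplus_{i=i_0}^{i_0+s}(\e\RR_\OO[1/p])^{h_i}[-i]\]
with the $h_i$ not all zero. Then $m_C(Z)\ne0$ for some main component $Z\ni y$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\p$ be finite, $\mathfrak b=\p\cap\Lambda$ and $\Lambda'=\widehat\Lambda_{\mathfrak b}$. There are distinguished polynomials $g_i(w_i)\in\Lambda[w_i]$ which act null-homotopically on $C_\p$. Put $A'=A/(g_1,\dots,g_s)$, which is finite free over $\Lambda$. The Koszul resolution shows that $C_\p$ is a retract of $C\otimes_AA'_\p$ in the derived category. In particular:
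\begin{equation}\label{eq:thick}
C_\p\otimes^{\mathbf L}_\Lambda\kappa(\mathfrak b)\text{ is a retract of an iterated extension of copies of }C\otimes_A\kappa(\p).
\end{equation}
Define $\nu_C(\p)=\rk(C_\p\otimes^{\mathbf L}_\Lambda\kappa(\mathfrak b))$. Then (2) holds. For a main component $Z$ with generic point $\eta$, define $m_C(Z)=\nu_C(\eta)/[\kappa(\eta):\Frac\Lambda]$.

(1) We may assume $\p\in X(C)$. The ring $A'\otimes\Lambda'$ acts on $C_\p\otimes_\Lambda\Lambda'$ in the derived category. Its direct factor $\widehat{A'_\p}$ cuts out a summand $C^\p$. This is a retract of $C\otimes_A\widehat{A'_\p}$, so it is perfect over $\RR_\Lambda\otimes\Lambda'$. Its closed fibre has rank $\nu_C(\p)$. By Lemma~\ref{lem:rank}, so does its fibre over an algebraic closure $\Omega$ of $\Frac\Lambda'$.

The latter fibre splits according to the $\Lambda'$-homomorphisms $\sigma:\widehat{A'_\p}\to\Omega$. If $\sigma$ has kernel $\eta$ in $A$, the corresponding summand is the $\sigma$-part of $C_\eta\otimes_{\Frac\Lambda}\Omega$. It vanishes unless $\eta$ is the generic point of a main component $Z$. In that case the $[\kappa(\eta):\Frac\Lambda]$ parts of $C_\eta\otimes\Omega$ are Galois conjugate, so each has rank $m_C(Z)$. Every main $Z\ni\p$ occurs, by faithful flatness of completion.

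(3) Suppose that the fibre at $x:A\to\OO'$ vanishes. Then $dh+hd=\varpi^j$ on $C\otimes_A\OO'$ for some $h$ and $j$. At any $\ov\Z_p$-point $x'$ congruent to $x$ modulo $\varpi^{j+1}$, the same matrices $h$ make $dh+hd$ equal to $\varpi^j$ times an automorphism. So the fibre at $x'$ vanishes too. These points form an analytic neighbourhood of $x$, and so are Zariski dense in $Z$. Choose $x'\in Z$ lying on no other component of $X(C)$. Then $\nu_C(x')=0$ by \eqref{eq:thick}, and $m_C(Z)=0$ by (1).

(4) The module $\e\RR_\OO[1/p]$ is projective, with endomorphism ring $E$. By \eqref{eq:thick}, $C_y\otimes^{\mathbf L}_\Lambda E$ is a finite sum of its shifts. So $\nu_C(y)$ is the usual Euler characteristic of $(C\e)_y\otimes^{\mathbf L}_\Lambda E$. By \eqref{eq:thick} again, this complex is unchanged when $(C\e)_y$ is replaced by its derived completion $M$ at $y$.

By hypothesis $M$ is a non-zero perfect complex over $\widehat A_y$ of amplitude at most $s$. Its support has codimension at least $s$. By \cite[Lemma~6.2]{CG}, it is a shift of a Cohen--Macaulay module of dimension $D-1$. A regular system of parameters of $\Lambda_{\mathfrak b}$ is a regular sequence on this module. Hence $\nu_C(y)\ne0$, and we apply (1).
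\end{proof}

\section{Setup}\label{sec:setup}

In Sections \ref{sec:setup}, \ref{sec:boundary} and \ref{sec:hecke}, $F$ is an imaginary CM field with $d=[F^+:\Q]$ which satisfies:
\begin{enumerate}
\item[(F1)] $p$, and each prime ramified in $F$, splits in some imaginary quadratic subfield of $F$.
\item[(F2)] The closure of $\OO_F^\times$ in $(\OO_F\otimes\Z_p)^\times$ has $\Z_p$-rank $r_p\ge4n^2[F_v:\Q_p]$ for all $v\mid p$.
\end{enumerate}
The letter $\Sigma$ denotes a finite $c$-stable set of finite places, containing the set $S_p$ of $p$-adic places, whose residue characteristics split in imaginary quadratic subfields. We fix a prime $\ell$ which splits completely in $F$ and is prime to all the sets $\Sigma$ in use.

Levels $K=\prod K_v$ are neat, and hyperspecial outside $\Sigma$. As in \cite[\S2.2]{ACC}, $X_K$ is the locally symmetric space of $\GL_{n,F}$, of dimension $n^2d-1$. Likewise $\til X_{\til K}$ is that of the quasi-split group $\til G=U(n,n)$, of dimension $2\til d$ with $\til d=n^2d$. We write $\til X^P_{\til K}$ for the boundary stratum of the Siegel parabolic $P$, and $H^*_!$ for the image of $H^*_c$ in $H^*$. The unramified Hecke algebras are $\TT^\Sigma$ and $\til\TT^\Sigma$, and $\mathcal S:\til\TT^\Sigma\to\TT^\Sigma$ is the unnormalized Satake map.

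Let $T$ be the diagonal torus. We say that $K_v$ is of \emph{Iwahori type} if it consists of the matrices in $\GL_n(\OO_{F_v})$ which are upper triangular modulo $\varpi_v^j$, with diagonal in a given subgroup $T_v\supset T(1+\varpi_v^j\OO_{F_v})$. Here $j\geq1$, and $j=1$ if $v\nmid p$. The operators $[t]=[K_vtK_v]$, for $t\in T(F_v)$ dominant, form a commutative monoid. A superscript $\ord$ denotes the summand on which they are invertible, at the places under consideration. On it they extend to an action of $T(F_v)$, and we define characters of $W_{F_v}$ by
\[\psi_{v,i}(\Art_{F_v}a)=\epsilon^{1-i}(\Art_{F_v}a)\,[\diag(1,\dots,a,\dots,1)]\qquad(a\text{ in position }i).\]
The same definitions apply to $\til G$ at split places, relative to any Borel subgroup containing the diagonal torus.

We use Scholze's theorem \cite[\S5.4]{Sch} in the following form; for our sets $\Sigma$ it is unconditional \cite[\S2.3]{ACC}. The image of $\TT^\Sigma$ acting on $H^*(X_K,\OO/\varpi^N)$ has an ideal $J$, nilpotent of degree bounded in terms of $n$ and $d$, modulo which there is a continuous determinant of $G_{F,\Sigma}$ whose Frobenius characteristic polynomials are the Hecke polynomials. The same holds for the groups $U(m,m)$ \cite[\S5]{NT16}.

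The following language keeps track of bounded nilpotence. Let $\TT_N$ be a sequence of commutative $\OO$-algebras. A \emph{point} is an $\OO$-algebra map $\theta$ from their ultraproduct to an algebraically closed field. Let $H_N$ be $\TT_N$-modules which are unions of finite submodules. We say that $\theta$ is in the \emph{support} of $(H_N)$ if it kills $\prod\Ann H_N'$ for some finite submodules $H'_N\subset H_N$. The support of an extension is the union of the supports. The same holds for filtrations of bounded length.

A point $\theta$ in the support of $H^*(X_{K_N},\OO/\varpi^N)$ kills $\prod J_N$. It therefore gives a semisimple representation $\rho_\theta$ of $\prod_NG_F$. By the Chebotarev density theorem, applied for each $N$, the representation depends only on $\theta$. It does not change if we enlarge the sets $\Sigma_N$. The representation attached in this way to $\theta\circ\mathcal S$ is $\rho_\theta\oplus\rho_\theta^\perp$.

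\section{Boundary cohomology}\label{sec:boundary}

Let $\Delta\in\til\TT^\Sigma$ be the product, over the places of $F^+$ above $\ell$, of the functions $\prod_{i\ne j}(\alpha_i/\alpha_j-\ell)$ of the Satake parameters.

\begin{prop}\label{prop:van}
A power of $\Delta$, independent of $\til K$ and $N$, kills $H^i_c(\til X_{\til K},\OO)$ and $H^i_c(\til X_{\til K},\OO/\varpi^N)$ for $i>\til d$, the groups $H^i(\til X_{\til K},\OO/\varpi^N)$ for $i<\til d$, and the torsion in $H^{\til d}(\til X_{\til K},\OO)$.
\end{prop}
\begin{proof}
By Poincar\'e duality and universal coefficients, it suffices to treat $H_c^i(\OO)$ for $i>\til d$. We may pass to the Shimura variety of the similitude group, in which $\til X_{\til K}$ is open and closed \cite[\S2.1]{CS}. The theorem of \cite[\S2.2]{AHTW} says that a fixed power of $p\Delta$ kills these groups. Since $H^i_c(\OO)/\varpi\subset H^i_c(k)$, it remains to find a fixed power of $\Delta$ which kills $H^i_c(\ov{\mathbf F}_p)$. We follow the method of \cite{Kos,AHTW}.

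Use Mantovan's product formula with compact supports \cite{HL}, and take derived coinvariants under the hyperspecial subgroup at $\ell$. This gives a filtration of $R\Gamma_c(\ov{\mathbf F}_p)$, indexed by the Newton strata $b$, with graded pieces
\[R\Gamma_c(\mathcal M_b)\otimes^{\mathbf L}_{J_b(\Q_\ell)}R\Gamma_{c-\partial}(\mathrm{Ig}^b)[2d_b].\]
Here $\mathcal M_b$ is the local Shimura variety at hyperspecial level, of dimension $\til d$, and $\Delta$ acts through its cohomology. The partially compactly supported cohomology of the Igusa variety lies in degrees at most $d_b$, by Artin vanishing \cite{CS,HL}. For ordinary $b$ we have $d_b=\til d$, so the piece lies in degrees at most $\til d$.

For the other $b$, the groups $H^i_c(\mathcal M_b,\ov{\mathbf F}_p)$ vanish on inverting $\Delta$ \cite[Theorem~1.1]{Kos}. They are finitely generated representations of $J_b(\Q_\ell)$ \cite[\S IX.3]{FS}, and $\Delta$ commutes with this group. So a power of $\Delta$ kills them. There are finitely many such groups, and they do not depend on $\til K$.
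\end{proof}

For the rest of this section, let $\ov v_N$ be places of $F^+$ below $\Sigma_N$. Assume either that they are all prime to $p$, or that they all equal one $p$-adic place. Let $\til K_N$ be levels of Iwahori type at $\ov v_N$; in the $p$-adic case assume that $\til K_{N,\ov v_N}$ has no element of order $p$. Let $\til\theta$ be a point for the unramified operators together with the operators $[t]$ at $\ov v_N$. Assume that on the former it equals $\theta\circ\mathcal S$, where $\rho_\theta$ is irreducible.

\begin{lem}\label{lem:strata}
For any sequence of levels, neither $\theta\circ\mathcal S$ nor its transpose under $g\mapsto g^{-1}$ is in the support of the $\OO/\varpi^N$-cohomology, with or without compact supports, of a boundary stratum other than $\til X^P$.
\end{lem}
\begin{proof}
This is the argument of \cite[\S\S3--4]{NT16} and \cite[Theorem~2.4.2]{ACC}. By induction on the strata it suffices to treat cohomology without supports. The Levi subgroup is $\GL_{a_1}\times\dots\times\GL_{a_r}\times U(m,m)$, with $0<a_1<n$. Apply the Leray spectral sequence for the nilmanifold fibration, then Hochschild--Serre to trivialize the resulting local systems, and then the K\"unneth formula. Each step gives a filtration of bounded length. So a point in the support comes, through the Satake map, from points in the supports for the factors of the Levi subgroup. Its representation then has a summand of dimension $a_1$. But $\rho_\theta\oplus\rho_\theta^\perp$ and its twisted dual have none.
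\end{proof}

\begin{prop}\label{prop:classical}
Suppose that $\til\theta(\Delta)\neq0$ and that $\til\theta$ is in the support of $H^*(\til X^P_{\til K_N},\OO/\varpi^N)^\ord$. Then there are levels $\til K'_N\subset\til K_N$, differing only at $p$-adic places other than $\ov v_N$, such that $\til\theta$ kills $\prod\Ann H^{\til d}_!(\til X_{\til K'_N},E)^\ord$.
\end{prop}
\begin{proof}
Coefficients are $\OO/\varpi^N$ unless shown. Call a sequence \emph{negligible} if its support for the unramified operators contains neither $\theta\circ\mathcal S$ nor its transpose. By Lemma~\ref{lem:strata}, the map $H^*(\partial\til X)\to H^*(\til X^P)$ has negligible kernel and cokernel. So $\til\theta$ is in the support of $H^*(\til X_{\til K_N})^\ord$ or of $H^*_c(\til X_{\til K_N})^\ord$.

Write $\mathbf H^i$ for the direct limit over all levels at the $p$-adic places other than $\ov v_N$. We claim that $\mathbf H^i(\til X^P)=0$ for $i\ge\til d$. First take the limit at all $p$-adic places. The higher cohomology of the unipotent radical dies, so the limit is induced from $\varinjlim H^i(X_K)$. An arithmetic group occurring in $X_K$ is a central extension, by $\OO_F^\times\cap K$, of a group of cohomological dimension at most $(n^2-1)d$. The intersection of the groups $(\OO_F^\times\cap K)\otimes\Z_p$ has rank $d-1-r_p$, so in the limit their cohomology vanishes above that degree. Thus the limit vanishes for $i\ge\til d-r_p$. This proves the claim if $\ov v_N\nmid p$. Otherwise $\til K_{N,\ov v_N}$ has $p$-cohomological dimension $4n^2[F^+_{\ov v_N}:\Q_p]\le r_p$, and the claim follows from Hochschild--Serre.

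Hence $\mathbf H^i(\partial\til X)$ is negligible for $i\ge\til d$. By Proposition~\ref{prop:van}, so are $\mathbf H^i(\til X)$ for $i\ne\til d$ and $\mathbf H^{\til d}(\til X)/\mathbf H_!^{\til d}(\til X)$. If $\til\theta$ is in the support of $H^*(\til X_{\til K_N})^\ord$, Hochschild--Serre now puts it in the support of $H^{\til d}_!(\til X_{\til K'_N})^\ord$ for suitable $\til K'_N$. If it is in the support of $H^*_c(\til X_{\til K_N})^\ord$, apply the same argument to the transposed Hecke action. Since $H_!^{\til d}$ is self-dual, Poincar\'e duality gives the same conclusion.

Finally, a fixed power of $\Delta$ kills the cokernel of $H_c^{\til d}(\OO)\to H_c^{\til d}(\OO/\varpi^N)$ and the torsion in $H^{\til d}(\OO)$. The proposition follows.
\end{proof}

\section{Galois deformation theory}\label{sec:galois}

\subsection{Local deformation rings}
For a representation $r$ of a local Galois group, and characters $\psi_1,\dots,\psi_n$, consider the identities
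\begin{gather}
\det(X-r(\sigma))=\textstyle\prod_i(X-\psi_i(\sigma)),\label{eq:char}\\
(r(\sigma_1)-\psi_1(\sigma_1))\cdots(r(\sigma_n)-\psi_n(\sigma_n))=0.\label{eq:ord}
\end{gather}
Let $R_v^\square$ be the lifting ring of the trivial representation $G_v\to\GL_n(k)$. For $v\mid p$ put $f=[F_v:\Q_p]$. Let $\Theta_v$ classify $n$-tuples of residually trivial characters of $G_v$ which are trivial on $\Art(\mu(F_v))$. It is a power series ring in $n(f+1)$ variables. Let $\YY_v\subset\Spec R_v^\square\hot\Theta_v$ be defined by \eqref{eq:char} and \eqref{eq:ord}. The next lemma is a version of results in \cite[\S3]{Tho15} and \cite[\S6.2]{ACC}.

\begin{lem}\label{lem:ordring}
Suppose that $\zeta_p\in F_v$ and $f\ge\binom n2+2$. Then $\YY_v$ has a geometrically irreducible $\OO$-flat component of dimension $1+n^2+fn(n+1)/2$ which contains every point where the $\psi_i$ are pairwise distinct. Any other component has dimension smaller by at least $3$.
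\end{lem}
\begin{proof}
Put $m=\binom n2$. Let $\mathcal G$ be the projective $R_v^\square\hot\Theta_v$-scheme of invariant flags with graded characters $\psi_1,\dots,\psi_n$. Its closed fibre is the flag variety, so it is connected. Up to extension of $k$, its completed local rings are power series rings in $m$ variables over the ring $R^\triangle$ of upper triangular lifts with diagonal $(\psi_i)$.

The maximal pro-$p$ quotient of $G_v$ has $f+2$ generators and one relation. So $R^\triangle$ is defined over $\Theta_v$ by $m$ equations in $(f+2)m$ variables. By local duality their Jacobian has rank $m$ wherever no $\psi_i/\psi_j$ equals $\epsilon$. The locus where some $\psi_i/\psi_j$, $i\ne j$, equals $1$ or $\epsilon$ has codimension $f+1\ge m+3$ in the ambient space. Thus $R^\triangle$ is a normal, $\OO$-flat complete intersection, and $\mathcal G$ is irreducible of the stated dimension. This remains true after enlarging $\OO$.

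A point of $\YY_v$ lies in the image of $\mathcal G$ after permuting the $\psi_i$, by \eqref{eq:char}. If the $\psi_i$ are distinct, then the images of the partial products in \eqref{eq:ord} span the unique flag with the given order. The lemma follows from the codimension estimate above.
\end{proof}

Let $R$ be a finite set of places $v\nmid p$ with $q_v\equiv1\pmod p$. For each, choose $n$ distinct characters $\chi_{v,i}:k(v)^\times\to\OO^\times$ of $p$-power order; we assume that they exist. Put $S=S_p\cup R$ and
\[R^\loc=\widehat{\textstyle\bigotimes}_{v\in S}R_v^\square\hot\widehat{\textstyle\bigotimes}_{v\mid p}\Theta_v,\qquad D^\loc=1+n^2|S|+n(n+1)d.\]
Define closed subsets $\YY_\chi,\YY_1\subset\Spec R^\loc$ as follows. At $v\mid p$ impose $\YY_v$. At $v\in R$ impose \eqref{eq:char} on inertia, with $\psi_i=\chi_{v,i}\circ\Art^{-1}$ and $\psi_i=1$ respectively. Lemma~\ref{lem:ordring}, Taylor's results (\cite[Proposition~3.1]{Tay}, and \cite[\S3]{Tho12} for small $p$) and \cite[Lemma~3.3]{BLGHT} give the following.

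\begin{lem}\label{lem:local}
Assume the hypotheses of Lemma~\ref{lem:ordring} at each $v\mid p$, and let $E$ be large enough. Each component of $\YY_1$ or $\YY_\chi$ either has dimension at most $D^\loc-2$, or is $\OO$-flat and geometrically irreducible of dimension $D^\loc$. Call the latter \emph{top} components. Then $\YY_\chi$ has a unique top component $\CC_\chi$. The special fibres of $\YY_1$ and $\YY_\chi$ agree. A generic point of the special fibre of a top component of $\YY_1$ lies on no other component of $\YY_1$.
\end{lem}

\subsection{Families over a patched Galois group}
Let $\ov\rho$ be given, and let $\Sigma_N=S\cup S_0\cup Q_N$. Here $S$ and $S_0$ are fixed, and $Q_N$ consists of $q$ places with $q_v\equiv1\pmod{p^N}$. Let $\Gamma_N$ be the quotient of $G_{F,\Sigma_N}$ obtained by replacing $\ker\ov\rho$ with its maximal pro-$p$ quotient. These groups have boundedly many generators. So they are quotients of one finitely generated profinite group $\Phi$, compatibly with $\ov\rho$ for almost all $N$.

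Let $\Gamma$ be the inverse limit of those finite quotients of $\Phi$ which factor through $\Gamma_N$ for almost all $N$. Over any finite ring, $\Gamma$ has the same representations and determinants as almost all $\Gamma_N$. Taking limits gives a surjection $\prod_NG_F\to\Gamma$, and continuous maps $G_v\to\Gamma$ for fixed $v$. We index the sets $Q_N$ by one set $Q$. For $v\in Q$, limits of Frobenius lifts and of generators of tame inertia give commuting elements $\varphi_v,\tau_v\in\Gamma$.

Let $R^\square$ classify lifts $r$ of $\ov\rho$ to $\Gamma$, together with residually trivial matrices $(\beta_v)_{v\in S}$. The lifts $\beta_v^{-1}r\beta_v|_{G_v}$ make it an algebra over the local lifting rings at $S$. Let $\widehat\Omega$ be its module of continuous relative differentials.

Put $B=(\OO\times_k\OO)[[t]]$. It has two maps to $\OO$ at $t=0$, and one map to $k[[t]]$.

\begin{thm}\label{thm:family}
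Let $F$ be an imaginary CM field with $\zeta_p\notin F$. Let $x,y:G_F\to\GL_n(\OO)$ be rich and finitely ramified, each with distinct Hodge--Tate weights, and with the same reduction $\ov\rho$. Assume that $y(\Frob_w)$ is generic for all but finitely many $w$.

There is a finite set of primes, containing $p$, with the following property. Let $F_1/\Q$ be a Galois CM field which has sufficiently large completions at these primes and is linearly disjoint from a certain number field. Replace $F$ by $FF_1$, and let $S$ be the set of places above these primes. Then $\zeta_p\notin F$, the representations $x,y$ are unramified outside $S$, and $\ov\rho|_{G_v}=1$ for $v\in S$. Moreover there exist:
\begin{itemize}
\item a prime $\ell$ split completely in $F$, a set $S_0=\{v_0,v_0^c\}$ of arbitrarily large residue characteristic, and $c$-stable sets $Q_N$ as above; all these places have degree one and are unramified over $\Q$, and the sets are disjoint from each other and from $S$;
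\item a representation $\rho_B:\Gamma\to\GL_n(B)$ with $\rho_B\bmod t=(x,y)$, whose specialization over $k[[t]]$ we call $z$,
\end{itemize}
such that the following hold.
\begin{enumerate}
\item For $v\in S$ we have $\rho_B|_{G_v}=\beta_v(x,y)\beta_v^{-1}$ with $\beta_v\equiv1\pmod t$.
\item $z$ is absolutely irreducible over $k((t))$, and $z(\Frob_w)$, $y(\Frob_w)$ are generic for $w\mid\ell$.
\item For $v\in Q$, each of $x(\varphi_v)$, $y(\varphi_v)$, $z(\varphi_v)$ has $n$ distinct eigenvalues.
\item At the one-dimensional primes of $R^\square$ given by $y$ and $z$ with the $\beta_v$, the fibre of $\widehat\Omega$ has dimension at most $g=n^2+nq-n^2d$.
\end{enumerate}
\end{thm}

The proof takes up the rest of this section.

\subsection{An approximate family}
Let $U$ consist of the $\sigma\in G_{F(\zeta_{p^\infty})}$ such that $\sigma$ and $\sigma^c$ map into the identity components of the projective Zariski closures of $x$ and $y$. It is normal in $G_F$, and has index prime to $p$ in $G_{F(\zeta_{p^\infty})}$. The identity components act irreducibly, so they are semisimple, and every open subgroup of $U$ has Zariski dense image in them. By Sen's theorem they contain elements with $n$ distinct eigenvalues. Put $\rho_0=(x,y)$ and
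\[\UU=\{(\gamma,\gamma')\in\GL_n(B)^2:(\gamma,\gamma')\bmod t=(\rho_0(\sigma),\rho_0(\sigma^c))\text{ for some }\sigma\in U\}.\]

An element of $\UU$ has six specializations, from its two coordinates and the three maps out of $B$. Under each of them, every open subgroup of $\UU$ has Zariski dense projective image in a connected semisimple group; over $k[[t]]$ this group is $\PGL_n$. Power maps on such groups are dominant. So for $\gamma\in\UU$ and $j\ge1$, the $h\in\UU$ for which all six discriminants of $\gamma h^j$ are non-zero form a dense open set.

Call an element \emph{regular} if its six discriminants are non-zero modulo the images of $\m_B^b$. Fix $\sigma_0\in G_F$ with $\ov\epsilon(\sigma_0)\ne1$. Using the compactness of $\UU$, choose $b$ so large that:
\begin{enumerate}
\item[(a)] For each $\gamma\in\UU$ there is $h\in\UU$ such that $\gamma h,\dots,\gamma h^{2n}$ are regular.
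\item[(b)] The $B$-span of the first coordinates of $\UU$ contains $\m_B^bM_n(B)$.
\item[(c)] The matrices $\ov\rho(\sigma_0)$ and $\ov\rho(\sigma_0^c)$ have lifts to $k[[t]]$ on which $\det(\mathrm{Ad}-\ov\epsilon(\sigma_0))$ is non-zero modulo $t^b$. The discriminant of $\diag(1+t,\dots,1+t^n)$ is non-zero in $k[t]/t^b$.
\end{enumerate}
Put $e=4b$ and $a=2e+1$.

Let $\mathcal P$ be the kernel of reduction modulo $t$ on $\GL_n(B/(\varpi^a,t^{a+1}))$. It is a finite $p$-group, on which $G_F$ acts through $\rho_0$. Choose a finite Galois extension $L/\Q$ containing $F(\zeta_p)$ such that $\rho_0\bmod\varpi^a$ is trivial on $G_L$ and $G_{L(\zeta_{p^\infty})}\subset U$. Let $\mathcal P'\cong\mathcal P^{[F:\Q]}$ be the induced $\Gal(L/\Q)$-group.

By Shafarevich's theorem, a split embedding problem with finite nilpotent kernel over a number field has a surjective solution \cite[\S9.6]{NSW}. So $G_\Q$ surjects onto $(\mathcal P'\times\mathcal P')\rtimes\Gal(L/\Q)$. The image of $G_{L(\zeta_{p^\infty})}$ in $\mathcal P'\times\mathcal P'$ is the kernel of a map to a cyclic $p$-group, so it surjects onto one of the two factors. Project to that factor, restrict to $G_F$, and project to $\mathcal P$. Together with $\rho_0$, this gives a lift
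\[\rho':G_F\to\GL_n(B/t(\varpi^a,t^a))\]
of $\rho_0$. Modulo $\m_B^{b+1}$, the image of $U$ under $(\rho',\rho'^c)$ equals the image of $\UU$.

The set of primes in the theorem consists of $p$ and the primes below the places where $\rho'$ is ramified or $y$ is not generic. We ask that the completions of $F_1$ trivialize $\rho'\bmod\varpi^a$ at these primes. Then $\rho'|_{G_v}=\rho_0|_{G_v}$ for $v\in S$. We also ask that $F_1$ be disjoint from $L'(\zeta_{p^\infty})$, where $L'$ is the solution field. This is a finite condition, because the Galois group has open Frattini subgroup. After we replace $F$ by $FF_1$ and $U$ by $U\cap G_{F_1}$, the properties of $U$ used above persist.

By (c) and the Chebotarev density theorem, we can choose $\ell\equiv1\pmod p$, and $v_0$ with $q_{v_0}\not\equiv1\pmod p$, with the following property. For $w\mid\ell$ or $w\in S_0$, every matrix over $k[[t]]$ which agrees with $\rho'(\Frob_w)$ modulo $t^b$ is generic.

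\subsection{Taylor--Wiles places}
Call $\sigma\in U$ regular if $(\rho'(\sigma),\rho'(\sigma^c))$ is. The next lemma replaces adequacy. Its proof is a quantitative form of Carayol's argument that a deformation is determined by its trace. We write $\vee$ for the Pontryagin dual.

\begin{lem}\label{lem:TW}
Let $r:G_{F,S'}\to\GL_n(B/J)$ be congruent to $\rho'$ modulo $\m_B^{b+1}\supset J$. Let $\ov B$ be a finite quotient of $B/(J,\varpi^{e+1}t)$. There are regular elements $\sigma_1,\dots,\sigma_s\in U$, with $s$ bounded in terms of $|S'|$, with the following property. If $W\subset\ov B^\vee$ is a submodule, and $\phi\in Z^1(G_{F,S'},M_n(W)(1))$ satisfies $\tr(\phi(\sigma_i)r(\sigma_i))=0$ for all $i$, then $\varpi^e\phi$ and $t^e\phi$ are coboundaries.
\end{lem}
\begin{proof}
Let $Z=Z^1(G_{F,S'},M_n(\ov B^\vee)(1))$. Each $\sigma\in U$ defines an element $\phi\mapsto\tr(\phi(\sigma)r(\sigma))$ of $\Hom_B(Z,\ov B^\vee)=Z^\vee$. The module $Z^\vee$ has $\dim Z[\m_B]$ generators, and this number is bounded in terms of $|S'|$. The local ring $B/\varpi^{e+1}t$ has dimension one, so its ideals have boundedly many generators. Hence so do the submodules of $Z^\vee$. Choose the $\sigma_i$ to generate the submodule spanned by all regular elements.

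Now let $\phi$ be as in the statement. Then $\partial(\sigma)=\phi(\sigma)r(\sigma)$ extends to a derivation $B[U]\to M_n(W)$, and $\tr\partial$ vanishes on regular elements. Given $\sigma\in U$, choose $h\in U$ by (a) so that $\sigma h,\dots,\sigma h^{2n}$ are regular. Let $f\in B[X]$ be a monic lift of the characteristic polynomial of $r(h)$. Then $\partial(\sigma f(h)^2)=0$ by Cayley--Hamilton. As $f(0)$ is a unit, we get $\tr\partial(\sigma)=0$. So $\tr\partial=0$.

Let $u\in\{\varpi,t\}$. By (b) and Nakayama's lemma, there are $E_{ij}\in B[U]$ with $r(E_{ij})=u^be_{ij}$. The equation $\tr\partial(\sigma E_{ij})=0$ reads
\[u^b\partial(\sigma)_{ji}=-\tr(r(\sigma)\partial(E_{ij})).\]
Thus $u^b\partial=\mathcal L\circ r$ for a linear map $\mathcal L:M_n(B)\to M_n(W)$. This map obeys the Leibniz rule on $u^bM_n(B)$. So $u^{2b}\mathcal L$ is a derivation of a matrix algebra, and is inner.

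Therefore $u^{3b}\phi$ is cohomologous to a cocycle which vanishes on $U$. The values of this cocycle commute with $r(U)$, so they become scalar on multiplying by $u^b$. It follows that $u^{4b}\phi$ comes from $H^1(G_F/U,W(1))$. This group equals $H^1(F(\zeta_{p^\infty})/F,W(1))$, because $[G_{F(\zeta_{p^\infty})}:U]$ is prime to $p$. It vanishes, because $\zeta_p\notin F$.
\end{proof}

By the Chebotarev density theorem, we may replace the $\sigma_i$ by Frobenius lifts $\varphi_v$ at places $v$ of degree one with new residue characteristics. We may take $q_v\equiv1$ modulo any given power of $p$.

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Fix $N>a$. We improve $\rho'$ to a representation $\rho_N$ over $B/t(\varpi^N,t^N)$, in two stages. In each stage we use a ring $B'$, the ideal $I=tB'$, and an element $u$ which is not a zero divisor on $I$:
\[\text{first }(B',u)=(B/\varpi^at,\ t),\qquad\text{then }(B',u)=(B/t^{N+1},\ \varpi).\]
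Each stage starts with a representation modulo $u^aI$ and ends with one modulo $u^NI$. At the start of each stage we add the places supplied by Lemma~\ref{lem:TW}. We take $\ov B=B/(\varpi^{a},t^{e+1})$ in the first stage, and $\ov B=B/(\varpi^{e+1}t,\varpi^N,t^N)$ in the second. In the first stage $\ov B$ is a fixed finite ring. The condition $\varpi^{e+1}t=0$ served only to bound $s$, and is not needed there. The total number of added places is bounded independently of $N$.

We maintain the following local shapes. At $v\in S$, we have $r|_{G_v}=\beta_v\rho_0\beta_v^{-1}$ with $\beta_v\equiv1\pmod t$. At an added place, $r$ is tame and
\[r(\tau_v)=1+s_vr(\varphi_v),\qquad s_v\in I.\]
The parameters $\beta_v$, $r(\varphi_v)$, $s_v$ can be lifted freely. Indeed, we take $q_v-1$ divisible by $p^N$ and by the exponents of the finitely many finite groups $1+M_n(I/u^jI)$ which occur, so the tame relation holds.

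Suppose that $r$ is given modulo $u^jI$, with $j\ge a$. Suppose that it agrees with the starting representation modulo $u^{a-e}I$, and that $s_v\in u^{a-e}I$ at the places added in this stage. Choose local lifts modulo $u^{j+e+1}I$. The obstruction to a global lift having these restrictions, up to conjugation, is a class
\[o\in H^2_c(M_n(u^jI/u^{j+e+1}I)).\]
Here the supports are compact at $S$ and at all added places.

Consider instead the problem of lifting $r\bmod u^{j-e}I$ modulo $u^{j+1}I$, with the same local lifts. This is again a square-zero problem, as $j\ge2e+1$. Its obstruction is the image of $o$ in $H^2_c(M_n(u^{j-e}I/u^{j+1}I))$. Identify both coefficient modules with $M_n(\mathcal N)$, where $\mathcal N=I/u^{e+1}I$. The image is then $u^eo$. The Galois action on $M_n(\mathcal N)$ is that of the starting representation, since $a-e=e+1$. By Poitou--Tate duality, $H^2_c(M_n(\mathcal N))$ is dual to $H^1(M_n(\mathcal N^\vee)(1))$.

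At a place $v$ added in this stage we have $s_v\mathcal N=0$. So varying $r(\varphi_v)$ changes the local lift by an arbitrary unramified cocycle. Varying $s_v$ by $\mu\in\mathcal N$ changes it by the cocycle $\varphi_v\mapsto0$, $\tau_v\mapsto\mu r(\varphi_v)$. A global class $\phi$ which is orthogonal to all these changes is unramified at each such $v$, and satisfies $\tr(\phi(\varphi_v)r(\varphi_v))=0$. By Lemma~\ref{lem:TW}, $\langle u^eo,\phi\rangle=\langle o,u^e\phi\rangle=0$.

Hence some change of the local lifts kills the obstruction. We obtain a representation modulo $u^{j+1}I$, of the required local shape, which agrees with $r$ modulo $u^{j-e}I$. This completes the induction.

Let $Q_N$ consist of the added places and their conjugates. Its size is a constant $q$ for almost all $N$. Let $\rho_B=\lim\rho_N$. Then (1) holds. Since $\rho_N\equiv\rho'\pmod{\m_B^{b+1}}$, properties (2) and (3) follow from (b), the choice of $\ell$, and regularity.

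For (4), let $(V,u)$ be $(\OO,\varpi)$ for $y$ and $(k[[t]],t)$ for $z$. Put $M=M_n(V/u^j)$, and write $h^i$ for lengths. The module $\Hom(\widehat\Omega,V/u^j)$ consists of the cocycles with values in $M$, together with trivializations at each $v\in S$. For almost all $N$, the Greenberg--Wiles formula gives its length as
\[(n^2-n^2d)j+\sum_{v\in Q_N\cup S_0}h^2(G_v,M)+h^1_{\perp}-h^0(G_F,M^\vee(1)).\]
Here $h^1_\perp$ is the length of the group of classes in $H^1(G_{F,S},M^\vee(1))$ which vanish at $Q_N\cup S_0$. This group has boundedly many generators. It is killed by $u^e$, by the choice of places in the second stage. By local duality, $h^2(G_v,M)\le nj+O(1)$ for $v\in Q_N$, and $h^2(G_v,M)=O(1)$ for $v\in S_0$. So the length is at most $gj+O(1)$ as $j\to\infty$.
\end{proof}

\section{Representations into Hecke algebras}\label{sec:hecke}

We return to the setting of Section~\ref{sec:setup}.

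\begin{thm}\label{thm:lgc}
Let $v_N\in\Sigma_N$ be all prime to $p$, or all equal to one $p$-adic place. Let $K_N$ be of Iwahori type at $v_N$ and $v_N^c$, and let $\theta$ be in the support of $H^*(X_{K_N},\OO/\varpi^N)^\ord$. Suppose that $\rho_\theta$ is irreducible and that $\rho_\theta(\Frob_w)$ is generic for all $w\mid\ell$. Then $\rho_\theta$ and the characters $\psi_i=\theta(\psi_{v_N,i})$ satisfy \eqref{eq:char} on $\prod_NW_{F_{v_N}}$. In the $p$-adic case they also satisfy \eqref{eq:ord}.
\end{thm}
\begin{proof}
We write $v$ for $v_N$, and fix a sequence $\varphi$ of Frobenius lifts at $v$. For $i\le n$ put $\psi_{2n+1-i}=\theta(\psi_{v^c,i})^{c,\vee}\epsilon^{1-2n}$.

We first twist. Let $m$ be a large prime, and enlarge $\OO$ to contain $\zeta_m$. By the Chebotarev density theorem there are Dirichlet characters $\eta_N$ of order $m$, each of prime conductor split in $F$, with $\eta_N(\ell)\neq1$ and $\eta_N(q_v)\ne1$. Twisting by $\eta_N\circ\mathbf N_{F/\Q}\circ\det$ multiplies $\rho_\theta,\psi_1,\dots,\psi_n$ by a character, and $\rho_\theta^\perp,\psi_{n+1},\dots,\psi_{2n}$ by its inverse. For large $m$, the non-trivial $m$-th roots of unity avoid any given finite set. So we may assume that $\theta(\mathcal S\Delta)\neq0$, and that:
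\begin{itemize}
\item[($*$)] no eigenvalue of $\varphi$ on $\rho_\theta\oplus\bigoplus_{i\le n}\psi_i$ is an eigenvalue on $\rho_\theta^\perp\oplus\bigoplus_{i>n}\psi_i$.
\end{itemize}

We keep only the unramified operators and those at $v$ and $v^c$. By Hochschild--Serre we may shrink the level at the other places of $\Sigma_N$. If $v\mid p$, we may also shrink $T_v$ and $T_{v^c}$, and increase the depth $j$, since ordinary cohomology is independent of $j$ \cite[\S5.2]{ACC}.

Let $\ov U$ be the unipotent radical of the parabolic opposite to $P$. In $\til G(F^+_{\ov v})=\GL_{2n}(F_v)$, use the Borel subgroup generated by $\ov U$ and the upper triangular matrices of the Levi subgroup. Choose levels $\til K_N$, decomposed with respect to $P$, with Levi part $K_N$, and of Iwahori type at $\ov v$ for this Borel subgroup. For $v\mid p$, we have made the level deep enough that it has no $p$-torsion at $\ov v$.

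The part of $\til X^P_{\til K}$ indexed by $P(\A^\infty_{F^+})\til K$ is open and closed. It is a bundle over $X_K$ with a section. Pullback followed by extension by zero therefore gives an injection $H^*(X_K)\to H^*(\til X^P_{\til K})$. It is compatible with $\mathcal S$ \cite[\S3]{NT16}.

It is also compatible with $[t]$, for $t$ dominant at $\ov v$. Indeed, put $\til K_P=\til K\cap P$. Since $t$ contracts $\til K\cap\ov U$, we have $\til Kt\til K=\til Kt\til K_P$ and $\til Kt\til K\cap P=\til K_Pt\til K_P$. This gives compatibility with extension by zero. Since $t^{-1}$ contracts the unipotent part of $\til K_P$, the map $\til K_Pt\til K_P/\til K_P\to KtK/K$ is bijective. This gives compatibility with pullback.

So $\theta$ induces a point $\til\theta$ to which Proposition~\ref{prop:classical} applies. Its representation is $\til\rho=\rho_\theta\oplus\rho_\theta^\perp$. Our Borel subgroup puts the block $\GL_n(F_v)$ first, so the characters of $\til\theta$ are $\psi_1,\dots,\psi_{2n}$, in this order.

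The eigensystems in $H^{\til d}_!(\til X_{\til K'_N},\ov\Q_p)^\ord$ come from square-integrable cohomological automorphic representations. These have Galois representations which are de Rham with the expected weights, and which satisfy local-global compatibility at $v$ up to semisimplification. For this see \cite[Theorem~2.3.3]{ACC} and \cite[Corollary~1.3]{HLTT}; the base change theorem \cite{Shin} used there covers the whole discrete spectrum. So \eqref{eq:char} holds for them in dimension $2n$. If $v\mid p$, ordinarity makes the Newton and Hodge slopes agree. Weak admissibility then gives an invariant flag with the $\psi_i$ in order, as in \cite[Theorem~2.4]{Tho15}. In particular
\begin{equation}\label{eq:trace}
\tr\Bigl(\til\rho(\sigma)\prod_{i=1}^{2n}(\til\rho(\sigma_i)-\psi_i(\sigma_i))\Bigr)=0
\end{equation}
holds for them, for all global $\sigma$ and local $\sigma_i$.

The nilradical of the Hecke algebra of $H_!^{\til d}(E)^\ord$ has bounded exponent, because Jacquet modules for the Borel subgroup have dimension at most $(2n)!$. Also $\til\theta$ kills $(\varpi^N)_N$. So, by the Chebotarev density theorem, both identities hold at $\til\theta$.

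Now the Brauer--Nesbitt theorem and ($*$) give \eqref{eq:char} for $\rho_\theta$. By ($*$), the irreducible representations $\rho_\theta$ and $\rho^\perp_\theta$ are not isomorphic. So \eqref{eq:trace} shows that the product in it vanishes. Take $\sigma_i=\varphi$ for $i>n$. These factors are invertible on $\rho_\theta$ by ($*$), and \eqref{eq:ord} follows.
\end{proof}

\section{Proofs of Theorem~\ref{thm:lift} and Theorem~\ref{thm:pot}}

\subsection{Reductions}
In Theorem~\ref{thm:lift} we may make solvable CM base changes, since $\rho$ and $r_\iota(\pi)$ remain irreducible \cite[\S6.5, \S6.6]{ACC}. So assume that $F$ is imaginary. After enlarging $E$, we can conjugate $x=\rho$ and $y=r_\iota(\pi)$ into $\GL_n(\OO)$ so that both reduce to $\ov\rho$. The representation $y$ has distinct Hodge--Tate weights by \cite{AHTW}. Its Frobenius elements are generic, because the local components of $\pi$ are. So Theorem~\ref{thm:family} applies.

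Using \cite[Lemma~4.1.2]{CHT}, choose $F_1/\Q$ solvable, with completions large enough that the following also hold.
\begin{itemize}
\item For $v\in R=S-S_p$, the representation $\pi_v$ has an Iwahori-fixed vector, $x$ is unipotent on inertia, and the characters $\chi_{v,i}$ exist.
\item For $v\mid p$, Lemma~\ref{lem:ordring} applies. The characters $\psi_{v,i}$ of $x$, and those of the ordinary vector of $\pi$, are algebraic on inertia and congruent to $1$ modulo $p$.
\end{itemize}
Adjoin to $F_1$ a real abelian field of large degree in which $p$ splits. Then (F2) holds, by Brumer's theorem on Leopoldt's conjecture \cite{Bru}. Finally adjoin imaginary quadratic fields in which $p$ splits, as in \cite[\S6.5]{ACC}, to obtain (F1). These choices can be made keeping the required linear disjointness.

Let $x_t,y_t:\Gamma\to\GL_n(\OO[[t]])$ be the two components of $\rho_B$. Enlarge $E$ so that Lemma~\ref{lem:local} holds, and so that $E$ contains the eigenvalues of $x(\varphi_v)$ and $y(\varphi_v)$ for $v\in Q$. Order the eigenvalues of each $y(\varphi_v)$.

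\subsection{The patched complexes}
For $v\in Q$, let $\Theta_v$ classify $n$-tuples of characters of $\varphi_v^{\widehat\Z}\times\tau_v^{\Z_p}$ whose values on $\varphi_v$ are congruent to these ordered eigenvalues. Put $\Theta=\widehat\bigotimes_{v\in S_p\cup Q}\Theta_v$. Let $R^\ps_\Phi$ and $R^\ps$ be the deformation rings of the determinant of $\ov\rho$ on $\Phi$ and on $\Gamma$. They are Noetherian \cite[\S3]{Che}.

Let $Y\subset\Spec R^\ps\hot\Theta$ be the subscheme defined by \eqref{eq:char} at $Q$. For $*\in\{1,\chi\}$, let $Y_*\subset Y$ be defined by the equations of $\YY_*$. Here \eqref{eq:ord} is read after multiplying by an arbitrary element of $\Gamma$ and taking the trace. Both $Y_*$ are finite over $\Spec R^\ps$.

Let $K$ be the level which is Iwahori at $S$, pro-$v_0$ Iwahori at $v_0$, and maximal elsewhere. It is neat, as $v_0$ has large residue characteristic. Define $K_N\subset K$ by taking levels of Iwahori type at $S_p\cup Q_N$. For $v\mid p$, the group $T_v$ is the kernel of the map to $(\OO_{F_v}^\times/\mu(F_v))^n\otimes\Z/p^N$, and the depth is large. For $v\in Q_N$, it is the kernel of the map to $(k(v)^\times)^n\otimes\Z/p^N$. Let $\TT_N$ be generated by $\TT^{\Sigma_N}$ and the torus operators at $S_p\cup Q_N$. Let $\m_N$ be its maximal ideal given by $\ov\rho$ and the residual characters above. Put
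\[C_{1,N}=R\Gamma(X_{K_N},\OO/\varpi^N)^\ord_{\m_N},\qquad C_{\chi,N}=R\Gamma(X_{K_N},\OO/\varpi^N(\chi^{-1}))^\ord_{\m_N}.\]
These are objects of the derived category of $\TT_N/\varpi^N$-modules \cite[\S2]{NT16}, with the same derived reduction modulo $\varpi$. Let $S_\infty=\OO[[\Z_p^{2nd+nq}]]\subset\Theta$ be the ring of diamond operators. Both complexes are perfect, of bounded amplitude, over its quotient $S_N=(\OO/\varpi^N)[(\Z/p^N)^{2nd+nq}]$.

Choose a surjection $A=S_\infty[[X_1,\dots,X_h]]\to R^\ps_\Phi\hot\Theta$. We include among the $X_i$, up to constants, the values $\psi_{v,i}(\varphi_v)$ for $v\in Q$. Let $T_N$ be the image of $\TT_N$ acting on $H^*(C_{1,N})\oplus H^*(C_{\chi,N})$. By Scholze's theorem and Hochschild--Serre at $R$, there is a surjection $A\to T_N/J_N$, with $J_N$ nilpotent of bounded degree. Lift the images of the $X_i$ to $\TT_N$, using the torus operators themselves for the coordinates just mentioned.

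The $X_i$ act nilpotently on cohomology. By the Koszul resolution, $C_{*,N}$ is then a perfect complex of bounded amplitude over $S_N[[X_1,\dots,X_h]]$. Choose the $r_N$ of Section~\ref{sec:rank} large enough. We obtain patched complexes $C_1,C_\chi$ over $\RR_A$ with $C_1/\varpi\simeq C_\chi/\varpi$.

\begin{lem}\label{lem:support}
We have $X(C_*)\subset\Spec R^\ps\hot\Theta$. A point of $X(C_*)$ which specializes to a point above $y$ or $z$ lies in $Y_*$.
\end{lem}
\begin{proof}
Let $\mathfrak c_N=\Ann_AH^*(C_{*,N})$, and let $\mathfrak c$ be the ideal of limits of sequences in $\prod\mathfrak c_N$. A fixed power of $\mathfrak c_N$ acts null-homotopically on $C_{*,N}$. Hence $X(C_*)\subset\Spec A/\mathfrak c$. Taking limits maps $\prod A/\mathfrak c_N$ onto $A/\mathfrak c$. Up to ideals of bounded nilpotence, $A/\mathfrak c_N$ is the Hecke algebra of $H^*(C_{*,N})$.

So a point of $X(C_*)$ gives a point $\theta$ in the support of $H^*(C_{*,N})$, and its determinant factors through $\Gamma$. By Hochschild--Serre, $\theta$ also lies in the support for constant coefficients and pro-$v$ Iwahori level at $v\in R$, with the diamond operators there acting by $*$. Irreducibility and genericity are open conditions. We conclude by Theorem~\ref{thm:lgc}.
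\end{proof}

\begin{lem}\label{lem:fibre}
Let $\xi\in\{x,y\}$, and let $\xi'$ be an $\OO$-point of $Y$ above $\xi$ whose characters at $p$ are those of $x$, respectively $\pi$. Then $C_1\otimes_A\kappa(\xi')$ is a finite sum of shifts of $\e\RR_\OO[1/p]$, with degrees in an interval of length $nd-1+h$. It is non-zero if $\xi=y$. If it is non-zero for $\xi=x$, then Theorem~\ref{thm:lift} holds.
\end{lem}
\begin{proof}
On $S_\infty$, the point $\xi'$ is trivial at $Q$ and is given by a dominant weight $\mu$ at $p$. By independence of level and weight \cite[\S5.2]{ACC}, the specialization of $C_{1,N}$ at this point of $S_\infty$ is the localized ordinary complex with coefficients $\mathcal V_\mu/\varpi^N$ and Iwahori level at $S\cup Q_N$.

We remove the level at $Q_N$ as in \cite[\S3]{NT23}. Modulo $\varpi^N$, the Iwahori--Hecke algebra at $v\in Q_N$ is the group algebra of $\Z^n\rtimes S_n$. Inclusion of spherical vectors gives a natural transformation
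\[\OO[\Z^n]\otimes_{\OO[\Z^n]^{S_n}}(-)^{\GL_n(\OO_{F_v})}\longrightarrow(-)^{\mathrm{Iw}_v}.\]
The trace map, together with dual bases for $\OO[\Z^n]$ over its invariants, gives an inverse up to multiplication by the discriminant. The discriminant is a polynomial in the $X_i$. It is non-zero at $\xi'$ by Theorem~\ref{thm:family}(3).

So the fibre at $\xi'$ may be computed from the source. This is a summand of $(n!)^q$ copies of $R\Gamma(X_K,\mathcal V_\mu/\varpi^N)^\ord$, and has bounded rank. Let $H$ be the corresponding summand of $(n!)^q$ copies of $H^*(X_K,\mathcal V_\mu)^\ord[1/p]$, on which the $X_i$ act by their limits. The fibre is $\e\RR_\OO[1/p]$ tensored with a perfect complex over $E$. The cohomology of this complex is the abutment of the Koszul spectral sequence for the operators $X_i-\xi'(X_i)$ on $H$. It is non-zero exactly when $\xi'$ is a joint eigenvalue on $H$.

A joint eigenvalue comes from a Hecke eigensystem at level $K$, together with orderings of the limiting Satake parameters at $Q$. If the discriminants are non-zero there, the Chebotarev density theorem identifies its determinant with the one attached to the eigensystem. Thus $\xi'$ occurs exactly when some ordinary eigensystem has Galois representation $\xi$ and the given characters at $p$. For $\xi=y$ this is supplied by $\pi$. As $\xi$ is irreducible, Franke's theorem shows that the generalized eigenspace is cuspidal. It therefore lies in an interval of degrees of length $nd-1$ \cite[\S2.4]{ACC}.
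\end{proof}

\subsection{The local structure at $y$ and $z$}
Let $\xi\in\{y,z\}$, and let $\xi'\in Y_1$ lie above $\xi$. Put $R'=R^\square\hot_{R^\ps}\OO(Y)$; it is an $R^\loc$-algebra. Choose a one-dimensional prime $\xi''$ of $R'$ lying above $\xi'$ and above the prime of $R^\square$ in Theorem~\ref{thm:family}(4). Let $\mathcal A_\xi$ be the completed local ring at $\xi''$. Since $\xi$ is absolutely irreducible, $Y_*$ and $\YY_*$ have the same preimage in $\Spec\mathcal A_\xi$.

\begin{lem}\label{lem:structure}
\begin{enumerate}
\item The map $\OO_{Y,\xi'}\to\mathcal A_\xi$ is flat, with closed fibre of dimension $\delta=n^2|S|+n^2-1$.
\item $\mathcal A_\xi$ is a quotient of a local ring $P_\xi$ which is finite \'etale over the completion of $R^\loc[[Z_1,\dots,Z_g]]$ at a one-dimensional prime.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The lifting ring of $\ov\rho$ is the completion, at a closed point, of a scheme of representations of finite type over $R^\ps$ \cite[\S3]{WE}. Over the absolutely irreducible locus this scheme is a $\PGL_n$-torsor \cite[Corollary~2.23]{Che}. Base change it to $Y$ and adjoin the $\beta_v$. The point $\xi''$ is finite over $\xi'$, so it is closed in its fibre. This gives (1).

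(2) At $v\in Q$, the $\psi_{v,i}(\varphi_v)$ are simple roots of a characteristic polynomial at $\xi''$. The $\psi_{v,i}(\tau_v)$ are then determined by the traces of $\tau_v\varphi_v^j$. So, by Theorem~\ref{thm:family}(4), the continuous differentials of $R'$ over $R^\loc$ are spanned at $\xi''$ by $dZ_1,\dots,dZ_g$, for some $Z_i\in\m_{R'}$.

The image of $\xi''$ in $\Spec R^\loc[[Z_1,\dots,Z_g]]$ is not the closed point. In characteristic $p$, this holds because a one-dimensional complete local domain over $k$ has continuous differentials of rank one. Hence each $R'/(\xi'')^j$ is finite over $R^\loc[[Z_1,\dots,Z_g]]$, and is unramified at $\xi''$. This gives (2).
\end{proof}

Put $D=D^\loc+g-\delta=2+nd+nq$. By Lemmas \ref{lem:local} and \ref{lem:structure}, the components of $Y_*$ through such a point $\xi'$ have dimension at most $D$, and their special fibres have dimension at most $D-1$. Note that $\dim A-D=nd-1+h$.

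There are finitely many points $\xi'$. By prime avoidance, we can write $A=\Lambda[[w_1,\dots,w_s]]$, with $\Lambda=\OO[[t_1,\dots,t_{D-1}]]$, so that all these components are finite over $\Lambda$. By Lemma~\ref{lem:support}, every prime specializing to a point of $Y_1$ above $z$ is then finite for both $C_1$ and $C_\chi$. The points of $Y_1$ above $y$ are finite for $C_1$.

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
\emph{From $y$ to $z$.} Let $y'$ be the point given by $\pi$ and our orderings. By Lemmas \ref{lem:fibre} and \ref{lem:support}, it lies in $Y_1$. By Proposition~\ref{prop:index}(4), it lies on a main component $Z\subset Y_1$ with $m_{C_1}(Z)\ne0$.

By Lemma~\ref{lem:structure}(1), the preimage of $Z$ in $\Spec\mathcal A_y$ has dimension $D^\loc+g-1$. So it contains a component of the preimage of $\YY_1$ in $\Spec P_y$. All residue fields here equal $E$, so $P_y$ is a power series ring over a completed local ring of $R^\loc$. Each such component therefore contains the whole fibre of $\Spec P_y\to\Spec R^\loc$ through the closed point.

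By Hensel's lemma for the eigenvalues at $Q$, the family $y_t$ defines a map $\mathcal A_y\to E[[t]]$. It lies in that fibre, by Theorem~\ref{thm:family}(1). So the image of $Z$ in $\Spec R^\ps$ contains the generic point of $y_t$. This image is closed. Hence $Z$ contains a point $z'$ above $z$.

\emph{Ihara avoidance at $z$.} Form $\mathcal A_z$ and $P_z$ at $z'$. Since $z|_{G_v}$ is trivial for $v\in S$, the map $R^\loc\to P_z$ is local. It is regular, by excellence. Let $\CC$ be a top component of $\YY_1$ or $\YY_\chi$. Its normalization is local with residue field $k$. The base change of the normalization to $P_z$ is therefore normal and local. So the preimage $\CC^\sharp\subset\Spec P_z$ of $\CC$ is irreducible.

By dimension, every main component of $X(C_*)$ through $z'$ is dominated by $\CC^\sharp\subset\Spec\mathcal A_z$ for some top component $\CC$ of $\YY_*$. In particular, $X(C_\chi)$ has at most one main component through $z'$.

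For each top component $\CC$ of $\YY_1$, choose a generic point $\p_\CC^\sharp$ of the special fibre of $\CC^\sharp$. By flatness and Lemma~\ref{lem:local}, it lies on $\CC_\chi^\sharp$. Its only proper generization over $\YY_1$ is the generic point of $\CC^\sharp$. If $\p_\CC^\sharp\in\Spec\mathcal A_z$, write $\p_\CC$ for its image in $Y$. By going-down, any main component of $X(C_1)$ through $\p_\CC$ is dominated by $\CC^\sharp$. So there is at most one.

Now let $\CC_0^\sharp$ dominate $Z$. By Proposition~\ref{prop:index}(1) and (2),
\[\nu_{C_\chi}(\p_{\CC_0})=\nu_{C_1}(\p_{\CC_0})\neq0.\]
So $X(C_\chi)$ has a main component through $z'$ with non-zero multiplicity, and it is dominated by $\CC_\chi^\sharp\subset\Spec\mathcal A_z$. Then $\p_\CC$ is defined for every top component $\CC$ of $\YY_1$, and
\[\nu_{C_1}(\p_\CC)=\nu_{C_\chi}(\p_\CC)\ne0.\]
We conclude that every such $\CC^\sharp$ dominates a main component $Z_\CC$ of $X(C_1)$ with $m_{C_1}(Z_\CC)\ne0$.

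\emph{From $z$ to $x$.} The characters of $x$ at each $v\mid p$ are pairwise distinct. So the local restrictions of $x$ define a point on a top component $\CC$ of $\YY_1$. Over an unramified extension of the completion of $\OO[[t]]$ at $(\varpi)$, we can order the eigenvalues of the $x_t(\varphi_v)$ so that they reduce to those of $z''$. Together with the constant characters at $p$, this makes $x_t$ a point of $\Spec\mathcal A_z$.

By Theorem~\ref{thm:family}(1), this point lies in $\CC^\sharp$. So its image lies in $Z_\CC$. Since $Z_\CC$ is finite over $\Spec R^\ps$, we can specialize to $t=0$. We obtain a point $x'\in Z_\CC$ as in Lemma~\ref{lem:fibre}. By Proposition~\ref{prop:index}(3), the fibre of $C_1$ at $x'$ is non-zero. Lemma~\ref{lem:fibre} completes the proof.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorem~\ref{thm:pot}]
We may assume that $F$ is imaginary. We use the following output of Qian's proofs of \cite[Theorems 1.1 and 1.4]{Qian}, which holds for every semisimple $\ov\rho$. There are a Galois CM extension $F'/F$, linearly disjoint from $F(\zeta_p)$, and an $\iota$-ordinary regular algebraic cuspidal $\pi$ over $F'$ with $\ov{r_\iota(\pi)}\cong\ov\rho|_{G_{F'}}$. Up to a twist and semisimplification, $r_\iota(\pi)$ is a summand $V$ of the cohomology of a smooth Dwork hypersurface. At the $p$-adic places, the monodromy operator of $V$ has a single Jordan block.

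We check that $V$ is rich. Let $V'$ be a non-zero proper subspace stable under an open subgroup. Since $V$ is pure, $\det V'$ is an algebraic Hecke character whose weight is $\dim V'$ times the weight of $V$. At a $p$-adic place, however, $V'$ is stable under monodromy. So it carries the $\dim V'$ smallest terms of a string of Frobenius eigenvalues $\alpha,q_v\alpha,\dots,q_v^{n-1}\alpha$. Comparing with $\det V$ gives a contradiction.

The identity component of the projective Zariski closure is thus semisimple. It contains a regular unipotent element, because $D_{\mathrm{st}}$ is a tensor functor. By Dynkin's classification it is $\PGL_2$, $\mathrm{PSp}_n$, $\mathrm{SO}_n$ with $n$ odd, $G_2$, or $\PGL_n$. Each of these is its own normalizer in $\PGL_n$. So the closure is connected, and $V$ is rich.

Theorem~\ref{thm:lift} now applies over $F'$. Algebraicity and the symmetry of the weights follow from \cite{Clo}. Meromorphic continuation follows from Brauer's theorem and solvable descent.
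\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SW}]
After a twist of finite order, each character in $\ov\rho$ is totally even or totally odd. So over some abelian totally real extension $F'/F$ we have $\ov\epsilon^2=1$ and $\ov\rho=1^{\oplus i}\oplus\ov\epsilon^{\oplus j}$. The condition on traces gives $|i-j|\le1$.

Take a prime congruent to $1$ modulo $p^2$. By \cite{Maz} there is a newform $f$ of weight $2$ and of that level which is Eisenstein modulo a prime above $p$. It is ordinary, since $a_p\equiv1+p$. It has no complex multiplication, since its level is prime. By \cite{NT21}, $\mathrm{Sym}^{n-1}f$ is cuspidal automorphic. It is ordinary, and its Galois representation is rich, with projective Zariski closure $\PGL_2$.

Its base change to $F'$, twisted by the Teichm\"uller lift of $\ov\epsilon$ if necessary, has residual representation $\ov\rho|_{G_{F'}}$. Apply Theorem~\ref{thm:lift} over $F'$, and then solvable descent.
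\end{proof}

\end{document}
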